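\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\E}{\mathbb E}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\eps}{\varepsilon}
\title{No Short Cuts: Lower Bounds for Approximate Certificates\\ of Graph and Hypergraph Clique Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the random $k$-uniform hypergraph $H\sim\cH(k,n,p)$ with $p$ constant. Its clique number is $O(\log n)$, but the best upper bound known to be certifiable in polynomial time is about $\sqrt n$. We prove unconditionally that short resolution and cutting planes certificates cannot come close to the truth, however much time is spent finding them.

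For random graphs with $p=1/2$, resolution needs superpolynomial length to certify even the almost polynomial bound $n^{o(1/\log\log n)}$. For every $k\ge2$, cutting planes with arbitrary coefficients needs superpolynomial length to certify the bound $2^{(\log n)^{c}}$, for any $c<1/(4k-4)$. For polylogarithmic bounds, the length required matches exhaustive search up to a factor $(\log\log n)^4$ in the exponent. The certificates may be arbitrary directed acyclic graphs. Published lower bounds for these systems on random graphs restrict the shape of the proof, the encoding, or the density.
\end{abstract}

\section{Introduction}
This paper concerns the length of certificates for upper bounds on the clique number $\omega(H)$ of $H\sim\cH(k,n,p)$, the $k$-uniform hypergraph on $[n]$ whose hyperedges are present independently with probability $p$. A set of vertices is a clique if all its $k$-subsets are hyperedges. For constant $p$ we have $\omega(H)=\Theta((\log n)^{1/(k-1)})$ with high probability \cite{KS98}, and exhaustive search certifies this in $n^{O(\omega(H))}$ steps. Polynomial time algorithms do far worse. For graphs, the Lov\'asz theta function certifies $O(\sqrt n)$. Guruswami, Kothari and Manohar \cite{GKM22} obtained $\tilde O(\sqrt n)$ for every $k$, and their certificates were sharpened in \cite{KLPR26}.

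The main evidence that this gap is inherent comes from lower bounds against low-degree methods \cite{BHKKMP16,KLPR26}. Such bounds do not exclude a short certificate that is tailored to the input and is hard to find. The distinction matters: for random 3-SAT, short certificates exist at densities where no efficient refutation algorithm is known \cite{FKO06}. One would therefore like lower bounds on \emph{length}. The two basic systems are resolution, which underlies SAT solvers and combinatorial clique algorithms, and cutting planes, which underlies integer programming.

For resolution this is a long-standing problem \cite{BGLR12}, even for the task of certifying $\omega(G)<s$ with $s$ just above the truth. Optimal bounds are known for tree-like \cite{BGL13} and regular \cite{ABRLNR21} resolution, and for a binary encoding of the statement \cite{LPRT17}. For general resolution and the standard encoding, the bounds of Beame, Impagliazzo and Sabharwal \cite{BIS07} and of Pang \cite{Pang21} apply to random graphs of density close to $1$, and Atserias \cite{Ats26} constructed hard worst-case graphs. For cutting planes, de Rezende, Engstr\"om, Ghannane, Janett and Riazanov \cite{REGJR26} treat the binary encoding on very dense random graphs, and leave constant density and the standard encoding open. At constant density, a length lower bound with a large gap between $s$ and $\omega(G)$ is known for Sherali--Adams with bounded coefficients \cite{RPR23}, a system incomparable with resolution.

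We prove lower bounds for both systems at constant density, and they persist when $s$ is far above the clique number. A \emph{resolution certificate} for $\omega(H)<s$ is a resolution refutation of the standard formula in variables $x_{i,v}$, $i\in[s]$, $v\in[n]$. Its clauses say that every $i$ selects exactly one vertex, no vertex is selected twice, and no $k$ indices select a non-hyperedge. A \emph{cutting planes certificate} starts from these clauses, or from the integer program
\[
\textstyle\sum_v x_v\ge s,\qquad \sum_{v\in e}x_v\le k-1\ \text{ for every non-hyperedge }e,\qquad 0\le x_v\le1 .
\]
It is a sequence of linear inequalities ending in $0\ge1$, each of which is an axiom or is implied over $\{0,1\}$ by two earlier ones. This semantic definition includes the usual rules, and also resolution. Length is the number of lines. Logarithms are in base $2$.

\begin{theorem}[Theorem \ref{thm:res}, specialized]\label{ithm:res}
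Let $G\sim\cH(2,n,1/2)$ and $s\le n^{o(1/\log\log n)}$. With high probability, every resolution certificate for $\omega(G)<s$ has superpolynomial length. If $s\le2^{(\log n)^{1-\eps}}$ for a constant $\eps>0$, the length is $n^{\Omega(\log\log n)}$.
\end{theorem}

\begin{theorem}[Theorem \ref{thm:cp}, specialized to constant $p$]\label{ithm:cp}
Fix $k\ge2$ and $p\in(0,1)$. Let $s\ge\log n$ satisfy $\log s=o((\log n)^{1/(4k-4)})$. With high probability over $H\sim\cH(k,n,p)$, every cutting planes certificate for $\omega(H)<s$ has length $n^{\Omega(\omega(H)/\log^4s)}$, which is superpolynomial.
\end{theorem}

Both proofs design an adversary who claims to know an $s$-clique, but can commit to only about $\omega(H)$ of its vertices at a time. The difficulty is that a certificate may forget a vertex and ask for it again, superpolynomially often. Any loss that the adversary suffers in one step therefore accumulates. For Theorem \ref{ithm:res} we avoid this with a potential function that charges each vertex only at the moment it is chosen. For Theorem \ref{ithm:cp} we use a hierarchy of partial commitments, and a packing linear program recovers the loss after each step.

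Several ingredients come from earlier work. The random thresholds of Lemma \ref{lem:thresholds} adapt Razborov's pigeon filter lemma \cite{Raz03}, and exceptional sets like those of Lemma \ref{lem:exceptional} appear in \cite{ABRLNR21}. In Section \ref{sec:cp}, the closure operation follows the sunflower arguments of Razborov \cite{Raz85} and Rossman \cite{Ros14}. Removing errors line by line follows \cite{HC99,GGKS20}, and the partition in Fact \ref{fact:spread} is from \cite{GPW17}. Lemma \ref{lem:exchange} plays the role of the conditioning lemma of \cite{CFKMP21}. Organizing a character expansion by vertex covers, as in Lemma \ref{lem:mixing}, is an idea from \cite{RPR23}.

\begin{remark}[What remains open]
Our bounds stop short of the spectral threshold. We do not prove a superpolynomial lower bound for $s=n^{\eps}$, and we do not reach the exponent $\Omega(\omega(H))$ of exhaustive search. We also prove nothing about the length of sum-of-squares certificates.
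\end{remark}

\section{The Resolution Lower Bound}
\label{sec:res}
This section proves the following statement, which contains Theorem \ref{ithm:res}. Throughout the paper $n$ is large, and ``with high probability'' in a lemma means with probability $1-\exp(-n^{\Omega(1)})$.

\begin{theorem}\label{thm:res}
There are constants $c,A_0>0$ such that the following holds. Let $A\ge A_0$ and $\log n\le s\le n^{1/(A\log\log n)}$. With probability $1-\exp(-n^{\Omega(1)})$ over $G\sim\cH(2,n,1/2)$, every resolution certificate for $\omega(G)<s$ has length at least $n^{c\log A}$.
\end{theorem}

We first isolate what we use about the encoding, both here and in Section \ref{sec:cp}. Fix disjoint \emph{blocks} $V_1,\dots,V_s\subseteq[n]$ of size $m=\lfloor n/s\rfloor$. A \emph{transversal} is an element of $V_1\times\dots\times V_s$. It defines an assignment to the variables, with two properties:
\begin{enumerate}
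\item[(E1)] each variable depends on at most one coordinate of the transversal;
\item[(E2)] each axiom either holds on all transversals, or fails only on transversals that contain one particular non-hyperedge.
\end{enumerate}
The binary encoding has these properties too. They remain true if we use more than $s$ blocks, so we are free to increase $s$.

\begin{proof}[Proof of Theorem \ref{thm:res}]
Set
\[
w=\lfloor0.01\log n\rfloor,\quad K=\log^4n,\quad J=\Big\lfloor\frac{0.05\log n}{\log K}\Big\rfloor,\quad \xi=\frac{J}{8\ln s},\quad d=\lfloor0.001\log\xi\rfloor .
\]
Then $\Omega(A)\le\xi\le\log n$, and $d\ge1$ if $A_0$ is large. It suffices to rule out a certificate of length $S\le n^{d/4}/4$. By (E1), the transversals falsifying a clause form a \emph{box} $Q=Q_1\times\dots\times Q_s$, where $Q_j\subseteq V_j$ consists of the vertices that falsify all literals belonging to block $j$. We identify clauses with their boxes.

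There are three steps. We first decide on which blocks of a box the adversary must commit. We then define a potential that keeps these blocks few. Finally we walk from the empty clause to an axiom.

\paragraph{Small and tiny blocks.}
For $T\subseteq[n]$, let $N_j(T)$ be the set of vertices of $V_j$ adjacent to all of $T\setminus V_j$. Define the normalized density
\[
D_j(Q,T)=2^{|T\setminus V_j|}\,|Q_j\cap N_j(T)|/m .
\]
It depends noticeably on only a few exceptional vertices.

\begin{lemma}\label{lem:exceptional}
With high probability, every box $Q$ has a set $X(Q)\subseteq[n]$ of size at most $n^{1/4}-1$ such that $|D_j(Q,T)-D_j(Q,T\cap X(Q))|\le n^{-0.08}$ for all $j$ and all $|T|\le2w$.
\end{lemma}

The proof is in Section \ref{sec:exceptional}. A \emph{view} is a pair $(Q,Y)$, where $Q$ is a box of the certificate and $Y\subseteq X(Q)$ has size at most $d$. There are at most $Sn^{d/4}\le n^{d/2}/4$ views. Given thresholds $\sigma_1,\dots,\sigma_s$, block $j$ is \emph{small} in the view if $D_j(Q,Y)<\sigma_j$, and \emph{tiny} if $D_j(Q,Y)<\sigma_j/K$. We fix the thresholds given by the next lemma, proved in Section \ref{sec:thresholds}.

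\begin{lemma}\label{lem:thresholds}
There are $\sigma_1,\dots,\sigma_s\in[n^{-0.05},1]$ such that every view with at most $w/4$ tiny blocks has at most $w/2$ small blocks.
\end{lemma}

\paragraph{The potential.}
Let $Z(Q,Y)$ be the union of the sets $Q_j\cap N_j(Y)$ over the tiny blocks $j$ of the view. Summing over the boxes of the certificate and over views, put
\[
\Phi(R)=\sum_Q n^{|R\cap X(Q)|/2}+\sum_{(Q,Y)}\xi^{|R\cap Z(Q,Y)|}.
\]
A list $R=(v_1,\dots,v_r)$ of $r\le w$ distinct vertices is \emph{balanced} if, for every $i$,
\[
\Phi(\{v_1,\dots,v_i\})-\Phi(\{v_1,\dots,v_{i-1}\})\le\Phi(\emptyset)/w .
\]

\begin{lemma}\label{lem:balanced}
Let $R$ be balanced.
\begin{enumerate}
\item[(1)] Every sublist of $R$ is balanced.
\item[(2)] For every view $(Q,Y)$ we have $|R\cap X(Q)|\le d$ and $|R\cap Z(Q,Y)|\le w/4$.
\item[(3)] Suppose $|R|<w$, $R\cap V_j=\emptyset$, and $W\subseteq N_j(R)$ satisfies $2^{|R|}|W|/m\ge\sigma_j/4$. Then appending some $v\in W$ to $R$ gives a balanced list.
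\end{enumerate}
\end{lemma}
The proof is in Section \ref{sec:balanced}.

\paragraph{The walk.}
We maintain a box $Q$ of the certificate and a balanced list $R$ such that:
\begin{enumerate}
\item[(a)] $R$ is a clique with at most one vertex in each block, and $R\cap V_j\subseteq Q_j$ for all $j$;
\item[(b)] $D_j(Q,R\cap X(Q))\ge\sigma_j$ for every block $j$ that $R$ misses.
\end{enumerate}
We start at the empty clause with $R=\emptyset$.

Suppose $Q$ is derived by resolving on a variable of block $i$. In each block $j\ne i$, the sides of both premises contain $Q_j$. In block $i$, their sides together cover $Q_i$. If $R$ has a vertex in $V_i$, let $Q'$ be a premise whose side contains it. Otherwise let $Q'$ be a premise whose side contains at least half of $Q_i\cap N_i(R)$. Then (a) holds for $Q'$.

Put $Y=R\cap X(Q')$. By Lemma \ref{lem:balanced}(2), $(Q',Y)$ is a view. Three applications of Lemma \ref{lem:exceptional} show that, for each block $j$ missed by $R$,
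\begin{equation}\label{eq:dense}
D_j(Q',T)\ge\sigma_j/2-3n^{-0.08}\ge\sigma_j/3\qquad\text{whenever }|T|\le w\text{ and }T\cap X(Q')=Y .
\end{equation}
Taking $T=Y$, we see that every tiny block of $(Q',Y)$ contains a vertex of $R$. Since $R$ is a clique, that vertex lies in $Z(Q',Y)$. So the view has at most $w/4$ tiny blocks, and hence at most $w/2$ small blocks.

Delete from $R$ every vertex that is neither in $Y$ nor in a small block. Then go through the small blocks $j$ missed by $R$. If $T$ is the current list, append a vertex of $W=(Q'_j\cap N_j(T))\setminus X(Q')$. Lemma \ref{lem:balanced}(3) allows this, by \eqref{eq:dense} and $2^wn^{1/4}/m\le\sigma_j/12$. The list always has at most $d+w/2<w$ vertices, and it meets $X(Q')$ exactly in $Y$. At the end it meets every small block, so (a) and (b) hold for $Q'$.

The walk ends at an axiom $Q$. By (a) and (b), all sides of $Q$ are nonempty, and the side of a block missed by $R$ has at least $2^{-d}\sigma_jm>1$ vertices. By (E2), two sides are singletons that form a non-edge. Both these vertices belong to the clique $R$, a contradiction.
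\end{proof}

\subsection{Exceptional vertices: proof of Lemma \ref{lem:exceptional}}
\label{sec:exceptional}
\begin{proof}
For $T\subseteq[n]\setminus V_j$ and $v\in V_j$, let $\chi_T(v)$ be $(-1)$ to the number of non-neighbors of $v$ in $T$. By Hoeffding's inequality and a union bound, with high probability $|\E_{v\in V_j}\chi_T(v)|\le n^{-0.4}$ for all $j$ and all $1\le|T|\le4w$.

Write $\widehat{Q}_j(T)=\E_{v\in V_j}[\mathbf 1_{Q_j}(v)\chi_T(v)]$. Suppose that $N$ sets $T$ of size at most $2w$ have $|\widehat Q_j(T)|\ge n^{-0.1}$. With suitable signs, Cauchy--Schwarz gives
\[
Nn^{-0.1}\le\Big(\E_v\big(\textstyle\sum_T\pm\chi_T(v)\big)^2\Big)^{1/2}\le(N+N^2n^{-0.4})^{1/2},
\]
so $N\le2n^{0.2}$. Let $X(Q)$ be the union of these sets over all $j$. Its size is at most $4swn^{0.2}\le n^{1/4}-1$. Finally, $D_j(Q,T)=\sum_{T'\subseteq T\setminus V_j}\widehat Q_j(T')$. The terms with $T'\not\subseteq X(Q)$ contribute at most $4^wn^{-0.1}\le n^{-0.08}$ in absolute value.
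\end{proof}

\subsection{Choosing the thresholds: proof of Lemma \ref{lem:thresholds}}
\label{sec:thresholds}
\begin{proof}
Let $\sigma_j=K^{-e_j}$, where the $e_j\in\{0,\dots,J\}$ are independent and $\Pr[e_j\le i]=s^{-2(J-i)/J}$. Fix a view, and let $q_j$ be the probability that block $j$ is tiny. At most one value of $e_j$ makes the block small but not tiny, and all lower values make it tiny. Since $s^{2/J}-1\le1/(2\xi)$, this value has probability at most $s^{-2}+q_j/(2\xi)$.

Let $N_1$ count the blocks that are small but not tiny, and let $N_2$ count the tiny ones. As $\xi\le s$,
\[
\E\big[\xi^{N_1}2^{-N_2}\big]\le\prod_j\big(1+\xi s^{-2}+q_j/2-q_j/2\big)\le3 .
\]
So the probability that $N_1>w/4$ and $N_2\le w/4$ is at most $3(2/\xi)^{w/4}\le3\xi^{-w/8}$. There are at most $n^{d/2}\le\xi^{0.0005\log n}$ views, and a union bound completes the proof.
\end{proof}

\subsection{Balanced lists: proof of Lemma \ref{lem:balanced}}
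\label{sec:balanced}
\begin{proof}
Each term of $\Phi$ has the form $\kappa^{|R\cap Z|}$ with $\kappa>1$. Appending $v$ increases it by $(\kappa-1)\kappa^{|R\cap Z|}\mathbf 1[v\in Z]$. This increment is monotone in $R$, which gives (1). Summing the increments gives $\Phi(R)\le2\Phi(\emptyset)\le n^{d/2}\le\xi^{w/4}$, which gives (2).

For (3), choose $v\in W$ uniformly. Since $|W|\ge n^{0.9}$, we have $\Pr[v\in X(Q)]\le1/(2w\sqrt n)$. If block $j$ is tiny in $(Q,Y)$, then Lemma \ref{lem:exceptional} and (2) give
\[
2^{|R|}|Z(Q,Y)\cap N_j(R)|/m\le D_j(Q,R\cup Y)\le2^dD_j(Q,Y)+n^{-0.08}\le2^{d+1}\sigma_j/K .
\]
Hence $\Pr[v\in Z(Q,Y)]\le2^{d+3}/K\le1/(2w\xi)$. If $j$ is not tiny, this probability is $0$. The expected increment is therefore at most $\Phi(R)/(2w)\le\Phi(\emptyset)/w$.
\end{proof}

\section{The Cutting Planes Lower Bound}
\label{sec:cp}
We now treat every uniformity and general density. Apart from blocks and transversals, the notation of Section \ref{sec:res} is not carried over.

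\begin{theorem}\label{thm:cp}
For every $k\ge2$ there is $c>0$ such that the following holds. Let $s\ge2$ with $\log^4s\le c\log n$, and let $1\le r\le s$ satisfy $p^{r^{k-1}}\ge1/n$. With probability $1-\exp(-n^{\Omega(1)})$ over $H\sim\cH(k,n,p)$, every cutting planes certificate for $\omega(H)<s$ has length at least $n^{\lfloor cr/\log^4s\rfloor}$.
\end{theorem}

For constant $p$, the choice $r=(\log_{1/p}n)^{1/(k-1)}=\Theta(\omega(H))$ gives Theorem \ref{ithm:cp}. The algorithm of \cite{GKM22} certifies a polylogarithmic bound in quasipolynomial time, by enumerating small sets of vertices. Theorem \ref{thm:cp} shows that cutting planes needs quasipolynomial length for any such bound.

\begin{proof}[Proof of Theorem \ref{thm:cp}]
Round $s$ up to a power of two, $s=2^L$. Set
\begin{gather*}
\delta=\frac1{100k^2},\qquad \rho=n^{\delta/(54L^3)},\qquad \Gamma=\rho^{50L^2},\qquad \Lambda_h=n\Gamma^{-h},\qquad \lambda_h=\Lambda_h\rho^{-4L},\\
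u=\Big\lfloor\frac{\delta r}{500L^3}\Big\rfloor,\qquad w=(3L+1)u,\qquad \ell=4w,\qquad \tau=\rho^{-3L^2u}.
\end{gather*}
For small enough $c$, the theorem is trivial unless $u\ge1$. We also have $\ell\le\delta r\le s$ and
\begin{equation}\label{eq:params}
\rho\ge s^{60},\qquad \lambda_L\ge n^{1-\delta},\qquad \ell^k+1\le n^\delta,\qquad p^{\ell^{k-1}}\ge n^{-\delta},\qquad p^{3u\ell^{k-2}}\ge\rho^{-1/2}.
\end{equation}
It suffices to rule out a certificate of length $S\le\rho^{2L^2u}=n^{\delta u/(27L)}$.

We define structured families of transversals, called frames, none of which falsifies an axiom throughout. We then pass through the certificate and forbid a few vertex sets at each line, until no frame falsifies that line throughout. Finally, we show that a frame survives to falsify $0\ge1$.

\paragraph{Spread distributions.}
A random set $\alpha$ is \emph{$\Lambda$-spread} if $\Pr[T\subseteq\alpha]\le\Lambda^{-|T|}$ for every $T$. All probability spaces are finite.

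\begin{fact}\label{fact:spread}
Let $\alpha$ be $\Lambda$-spread, and let $\Theta\ge1$.
\begin{enumerate}
\item[(1)] Conditioned on an event of probability at least $1/2$, $\alpha$ is $\Lambda/2$-spread.
\item[(2)] If $\alpha'$ is $\Lambda$-spread given each value of $\alpha$, then $\alpha\cup\alpha'$ is $\Lambda/2$-spread.
\item[(3)] There are disjoint events $E_\beta$, indexed by sets $\beta$ called \emph{kernels at threshold $\Theta$}, with the following properties. We have $\Pr[E_\beta]\ge\Theta^{-|\beta|}/2$. Given $E_\beta$, the set $\alpha$ contains $\beta$, and $\alpha\setminus\beta$ is $\Theta$-spread. A kernel drawn with probability proportional to $\Pr[E_\beta]$ is $\Lambda/2$-spread.
\end{enumerate}
\end{fact}
Item (1) is immediate, and (2) follows by summing over the ways to split $T$. For (3), take a maximal $\beta$ with $\Pr[\beta\subseteq\alpha]\ge\Theta^{-|\beta|}$ and let $E_\beta=\{\beta\subseteq\alpha\}$. Condition on the complement and repeat, until the events cover probability at least $1/2$. The last assertion then follows from (1).

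\paragraph{Forbidden sets.}
Place the blocks at the leaves of a complete binary tree of height $L$. Let $V(a)$ be the union of the blocks below a node $a$. For a leaf $i$ and a vertex $v\in V_j$, put $\wt_i(v)=1/\lambda_h$, where $h$ is the height of the lowest common ancestor of $i$ and $j$. Put $\wt_i(T)=\prod_{v\in T}\wt_i(v)$.

Each leaf $i$ keeps a list $\cB_i$, initially empty. The sets \emph{forbidden at $i$} form the smallest family of sets of size at most $w$ that contains $\cB_i$, is closed under supersets of size at most $w$, and obeys this rule:
\begin{quote}
$R$ is forbidden if there is a random set $\beta$, disjoint from $R$, such that $R\cup\beta$ is always forbidden and $\Pr[T\subseteq\beta]\le\wt_i(T)$ for all $T$.
\end{quote}

\begin{lemma}\label{lem:closure}
If $\sum_{T\in\cB_i}\wt_i(T)\le\frac12(10w^2\ln n)^{-w}$, then $\emptyset$ is not forbidden at $i$.
\end{lemma}
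The proof is in Section \ref{sec:closure}.

\paragraph{Frames.}
A \emph{frame} of quality $q\ge0$ at a node $a$, with \emph{context} $R\subseteq[n]$, is defined recursively.
\begin{itemize}
\item At a leaf $i$, we require that $R$ is a clique of size at most $w$, has exactly one vertex in $V_i$, and is not forbidden at $i$. The frame \emph{generates} that vertex.
\item At height $h\ge1$, the frame consists of one \emph{branch} to each child $b$. A branch of quality $q$ with context $R$ is a $\Lambda_h\rho^q$-spread distribution on sets $\alpha\subseteq V(b)\setminus R$ of size at most $3u$, together with a frame of quality $q$ at $b$ with context $R\cup\alpha$ for each $\alpha$ in the support. A branch generates everything that its frames generate. The frame generates the Cartesian product of the two sets generated by its branches.
\end{itemize}
Every context lies in a leaf context, and so is a clique. Informally, a vertex of $V(a)$ in the context at $a$ is a commitment visible to the blocks below $a$. The more predictable a vertex is, the higher in the tree it must be committed.

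A \emph{full frame} is a frame of quality $0$ at the root. It \emph{lies in} a set of transversals if it generates a subset of that set. Sampling down a full frame gives a random context $R_i$ at each leaf $i$.

A \emph{rough frame} is defined like a frame, except that a branch from height $h$ draws $\alpha=\beta\sqcup\beta'$ in two stages. The set $\beta$ is $\Lambda_h/\rho$-spread, the set $\beta'$ is $\Lambda_h\rho^{2L}$-spread given $\beta$, and both have size at most $u$. The frame at the child may depend on the pair $(\beta,\beta')$. Leaf contexts have size at most $(2L+1)u$.

By (E1), the transversals falsifying a line form a \emph{halfspace}, that is, a set $\{x:\sum_ig_i(x_i)>t\}$ for some real functions $g_i$. The next two lemmas carry frames from a line to its premises.

\begin{lemma}[Merging]\label{lem:merge}
Let $Q\subseteq Q'\cup Q''$ be halfspaces. Suppose that finitely many full frames $F$ lying in $Q$ have weights $c_F\ge0$ with $\sum_Fc_F\ge\tau$ and
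\begin{equation}\label{eq:packing}
\sum_Fc_F\Pr_F[T\subseteq R_i]\le\wt_i(T)\qquad\text{for all leaves }i\text{ and all }|T|\le w .
\end{equation}
Then some rough frame at the root lies in $Q'$ or in $Q''$.
\end{lemma}

\begin{lemma}[Restoring]\label{lem:restore}
With high probability over $H$, the following holds for all lists $\cB_i$. If a rough frame at the root lies in a set of transversals, then so does a full frame.
\end{lemma}
We prove these in Sections \ref{sec:merge} and \ref{sec:restore}.

\paragraph{Processing the certificate.}
We go through the lines in order, and ensure that no full frame lies in the halfspace of a processed line. Enlarging the lists only destroys frames, so this property persists.

Axioms need no action. Indeed, if $v\in V_i$ is not in the root context of a full frame, then $\Pr[v\in R_i]\le L/\Lambda_L<1$. So a vertex common to all generated transversals belongs to the root context. That context is a clique, so by (E2) the frame does not lie in the halfspace of an axiom.

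Now let $Q$ be the halfspace of a derived line, and let $Q',Q''$ be those of its premises. The \emph{shape} of a frame records the supports of its distributions, but not the probabilities. Choose one full frame lying in $Q$ of each possible shape, and maximize $\sum_Fc_F$ subject to $c_F\ge0$ and \eqref{eq:packing}. By Lemmas \ref{lem:merge} and \ref{lem:restore}, the maximum is less than $\tau$.

Add $T$ to $\cB_i$ whenever the constraint for $(i,T)$ is tight. Every chosen $F$ has $\Pr_F[T\subseteq R_i]>0$ for some tight constraint, since otherwise we could increase $c_F$. So no shape survives in $Q$. As $R_i$ has at most $2^w$ subsets, the weight added to $\cB_i$ is
\[
\sum_{T\text{ tight}}\wt_i(T)=\sum_Fc_F\sum_{T\text{ tight}}\Pr_F[T\subseteq R_i]\le2^w\tau .
\]

At the end, each list has weight at most $S2^w\tau\le2^w\rho^{-L^2u}$. We have $w\le4Lu$, and $(40w^2\ln n)^4\le\rho$ because $\rho\ge s^{60}$ and $\log\rho=\Omega(\log^{1/4}n)$. So Lemma \ref{lem:closure} shows that $\emptyset$ is forbidden at no leaf. By the closure rule, fewer than $\lambda_0\le m/2$ singletons of $V_i$ are forbidden at $i$. Let the branch to leaf $i$ be uniform on the remaining singletons, of which there are at least $m/2\ge\Lambda_1$. Let all higher branches choose $\emptyset$. This is a full frame with empty root context. It lies in the halfspace of the line $0\ge1$, a contradiction.
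\end{proof}

\subsection{Light lists are harmless: proof of Lemma \ref{lem:closure}}
\label{sec:closure}
\begin{proof}
Let $\Omega_0$ contain each vertex $v$ independently with probability $\theta_v=w\cdot\wt_i(v)$. For $\beta$ as in the closure rule, let $Z=\E_\beta\big[\mathbf 1[\beta\subseteq\Omega_0]\prod_{v\in\beta}\theta_v^{-1}\big]$. Then $\E Z=1$. If $\beta'$ is an independent copy of $\beta$,
\[
\E Z^2=\E_{\beta,\beta'}\prod_{v\in\beta\cap\beta'}\theta_v^{-1}\le\E_\beta\sum_{T\subseteq\beta}w^{-|T|}\le(1+1/w)^w\le3 .
\]
So $\Omega_0$ contains a set in the support of $\beta$ with probability at least $1/3$.

Let $\Omega$ be the union of $\lceil3(w+1)\ln n\rceil\le10w\ln n$ independent copies of $\Omega_0$. We track the probability that $\Omega$ contains a member of the family as the closure is built. For $\cB_i$ it is at most $1/2$, by hypothesis. Adding a superset does not change it. Adding $R$ by the closure rule increases it by at most the probability that $\Omega$ contains no set in the support of $\beta$, which is at most $n^{-w-1}$. At most $2n^w$ sets are added, so the final probability is below $1$. Hence $\emptyset$ is not forbidden.
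\end{proof}

\subsection{Merging many frames: proof of Lemma \ref{lem:merge}}
\label{sec:merge}
\begin{proof}
Choose $F$ with probability proportional to $c_F$ and sample down the tree. This gives a random frame $F_a$ with context $R_a$ at each node $a$. By \eqref{eq:packing},
\begin{equation}\label{eq:flat}
\Pr[T\subseteq R_i]\le\wt_i(T)/\tau\qquad\text{for all leaves }i\text{ and all }T.
\end{equation}
Write $Q=\{x:\sum_ig_i(x_i)>t_0\}$. The \emph{value} of a frame or branch is the minimum of $\sum g_i(x_i)$ over the tuples it generates, where the sum is over its own blocks.

\paragraph{Construction.}
We build a rough frame from the top down. At a node $a$ of height $h$ we are given an event $E$, determined by the sampling down to $a$, a set $K$ and a number $t$. Conditioned on $E$, we assume that $K\subseteq R_a$, that $(R_a\setminus K)\cap V(a)$ is $\Lambda_h$-spread, and that $F_a$ has value at least $t$. We produce a rough frame at $a$ with context $K$ and value at least $t$.

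At the root, let $K$ be maximal with $\Pr[K\subseteq R_a]\ge\Lambda_L^{-|K|}$, and let $E=\{K\subseteq R_a\}$. Let $t>t_0$ be the least value of the given frames. We regard this $K$ as a kernel at threshold $\Lambda_L$, \emph{charged} to the root.

At a leaf $i$, the set $(R_i\setminus K)\cap V_i$ is $n$-spread, and $|V_i|<n$. So it is sometimes empty, and $K$ contains the vertex of $R_i$ in $V_i$. Being a subset of $R_i$, the set $K$ is a clique and is not forbidden. It is the required leaf context.

At an internal node, let $t_b$ be the value of the branch of $F_a$ to the child $b$. Let $t_b^*$ be the largest number with $\Pr[t_b\ge t_b^*\mid E]\ge1/2$. Then $\Pr[t_b>t_b^*\mid E]<1/2$ for both children. So some outcome has $t_b\le t_b^*$ for both, and the two numbers $t_b^*$ sum to at least $t$.

We treat each child $b$ separately. Condition on $E$ and on $t_b\ge t_b^*$. By Fact \ref{fact:spread}(1) and (2), the set $(R_b\setminus K)\cap V(b)$ is $\Lambda_h/4$-spread. Apply Fact \ref{fact:spread}(3) to it at threshold $\Lambda_h\rho^{2L+1}$, and charge the kernels $\beta$ to $a$. Within each resulting event, apply it again to the rest of the set at threshold $\Lambda_{h-1}$, and charge the kernels $\beta'$ to $b$. Recurse at $b$ with the new event, the set $K\cup\beta\cup\beta'$ and the number $t_b^*$. The kernels $\beta$ are $\Lambda_h/8$-spread. Given $\beta$, the kernels $\beta'$ are $\Lambda_h\rho^{2L+1}/2$-spread.

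\paragraph{Every kernel has size at most $u$.}
A kernel charged to a leaf has size at most $1$. Suppose $\beta$ is the first kernel of size greater than $u$ along some path of the construction, and that it is charged to $a$. Let $K$ be the union of the kernels so far, including $\beta$, and let $E$ be the current event. Then $|K|\le3L|\beta|$. Choose a leaf $i$ below a child of $a$ whose blocks contain at least half of $\beta$. On $E$ we have $K\subseteq R_i$.

Let $\Theta_v$ be the threshold of the kernel containing $v$. By construction, $\Pr[E]\ge8^{-L}\prod_{v\in K}\Theta_v^{-1}$. If $v$ is charged to a node of height $h$, then that node is an ancestor of both $i$ and the block of $v$. Hence
\[
\Theta_v\wt_i(v)\le\Lambda_h\rho^{2L+1}/\lambda_h\le\rho^{7L}.
\]
For at least half of $\beta$ there is a lower common ancestor, which gains a factor $\Gamma^{-1}$. Now \eqref{eq:flat} gives
\[
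\tau\le8^L\rho^{7L|K|}\Gamma^{-|\beta|/2}\le8^L\rho^{-4L^2|\beta|}<\rho^{-3L^2u}=\tau,
\]
which is absurd. We have thus built a rough frame in $Q$, with a factor of at least $2$ to spare in every spread parameter.

\paragraph{Passing to a premise.}
Write $Q'=\{x:\sum_ig'_i(x_i)>t'\}$. Assign numbers to the rough frame from the bottom up. A leaf generating $v$ gets $g_i'(v)$. Each stage of a branch gets a median of the numbers below it. A frame gets the sum over its two branches. Let $\mu$ be the number at the root.

If $\mu>t'$, condition every stage on being at least its median. The resulting rough frame lies in $Q'$. Otherwise condition every stage on being at most its median. The result avoids $Q'$, and so lies in $Q''$. In both cases the spread parameters lose only a factor $2$, by Fact \ref{fact:spread}(1).
\end{proof}

\subsection{Restoring a rough frame: proof of Lemma \ref{lem:restore}}
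\label{sec:restore}
We move the first stage of each branch into the context of its parent. This requires making those vertices compatible with everything under the other branch. Given $R$, call disjoint sets $\alpha,\beta$ outside $R$ \emph{compatible} if every $k$-subset of $R\cup\alpha\cup\beta$ meeting both $\alpha$ and $\beta$ is a hyperedge. If $R\cup\alpha$ and $R\cup\beta$ are cliques, this says that their union is a clique. Put $\eps=s^{-20}$.

\begin{lemma}[Exchange]\label{lem:exchange}
With high probability the following holds. Let $V(a)\cap V(a')=\emptyset$, $|R|\le w$ and $\eta\ge\eps$. Let $\sigma$ be a $\Theta_1$-spread distribution on sets $\beta\subseteq V(a)\setminus R$, and let $\nu$ be a $\Theta_2$-spread distribution on sets $\alpha\subseteq V(a')\setminus R$. Assume $\Theta_1,\Theta_2\ge n^{1-\delta}$ and that all these sets have size at most $3u$. Below, $\alpha$ and $\beta$ range over the supports. Suppose $\cN_1,\cN_2$ are sets of pairs such that:
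\begin{enumerate}
\item[(1)] for each $\alpha$, every $\Theta_1/\rho$-spread distribution on compatible $\beta$ has $\Pr[(\alpha,\beta)\in\cN_1]\le\eta$;
\item[(2)] for each $\beta$, every $\Theta_2/\rho$-spread distribution on compatible $\alpha$ has $\Pr[(\alpha,\beta)\in\cN_2]\le\eta$.
\end{enumerate}
Then with probability at least $1-26\eta$ over $\beta\sim\sigma$, there is a $\Theta_2/\rho$-spread distribution on compatible sets $\alpha$ with $(\alpha,\beta)\notin\cN_1\cup\cN_2$.
\end{lemma}

We prove this in Section \ref{sec:exchange}. Consider a frame or branch of quality $q\ge1$ with context $R$. We say that $\beta$ can be \emph{inserted} into it if we can shrink its supports, change its probabilities, and add $\beta$ to every context, so as to obtain a frame or branch of quality $q-1$.

\begin{claim}\label{claim:insert}
Let a node of height $g$ have children $b_1,b_2$, and let $b$ be a node of height $h$ in the subtree of $b_1$. Let $\beta\subseteq V(b_2)\setminus R$ be a random set of size at most $u$ such that $R\cup\beta$ is always a clique. Consider frames and branches of quality at least $1$, with context $R$ and leaf contexts of size at most $w-u$.
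\begin{enumerate}
\item[(1)] If $\beta$ is $\lambda_g\rho^{h+1}$-spread, it can be inserted into a given frame at $b$, except with probability $52^h\eps$.
\item[(2)] If $\beta$ is $\lambda_g\rho^{h+2}$-spread, it can be inserted into a given branch to $b$, except with probability $26\cdot52^h\eps$.
\end{enumerate}
\end{claim}
\begin{proof}
For (1) with $h=0$, insertion fails only if $R\cup\beta$ is forbidden at $b$. If this had probability at least $1/\rho$, then $\beta$ conditioned on it would be $\lambda_g$-spread. Every vertex of $V(b_2)$ has weight $1/\lambda_g$ at $b$, so $R$ would be forbidden, which it is not. The failure probability is thus below $1/\rho\le\eps$.

Item (2) at height $h$ follows from (1) at height $h$ by Lemma \ref{lem:exchange}. Take $\nu$ to be the distribution of the branch and $\cN_2=\emptyset$. Let $\cN_1$ consist of the pairs for which $\beta$ cannot be inserted into the frame with context $R\cup\alpha$. Item (1) at height $h+1$ follows by applying (2) to both branches.
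\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:restore}]
We show the following by induction on $h$. For every rough frame with context $R$ at a node $a$ of height $h$, there is a $\Lambda_h\rho^{-2}$-spread distribution on sets $\gamma\subseteq V(a)\setminus R$ of size at most $2u$. For each such $\gamma$ there is a frame of quality $2(L-h)$ at $a$ with context $R\cup\gamma$. This frame generates a subset of what the rough frame generates, and its leaf contexts have size at most $(2L+1+h)u$. The case $h=L$ is the lemma. For $h=0$, take $\gamma=\emptyset$.

Let $h\ge1$, and let $\beta_1,\beta_2$ be the first stages of the two branches. Fix a value of $\beta_j$. Draw the second stage $\beta'$, and then the set $\gamma$ given by induction for the child. By Fact \ref{fact:spread}(2), the set $\beta'\cup\gamma$ is $\Lambda_h\rho^{2L}/2$-spread, and it has size at most $3u$. This defines an ordinary branch $B_j(\beta_j)$ of quality $2(L-h)+1$ with context $R\cup\beta_j$. Its leaf contexts have size at most $(2L+h)u\le w-u$.

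Apply Lemma \ref{lem:exchange} with $\beta=\beta_1$, $\alpha=\beta_2$ and $\Theta_1=\Theta_2=\Lambda_h/\rho$. Let $\cN_1$ consist of the pairs for which $\beta_1$ cannot be inserted into $B_2(\beta_2)$, and define $\cN_2$ symmetrically. Since $\Lambda_h\rho^{-2}\ge\lambda_h\rho^{h+1}$, Claim \ref{claim:insert}(2) verifies both hypotheses with $\eta=52^L\eps$. Moreover $26\eta\le1/2$. So with probability at least $1/2$ over $\beta_1$, there is a $\Lambda_h\rho^{-2}$-spread distribution on sets $\beta_2$ for which both insertions succeed.

Condition $\beta_1$ on this event, draw $\beta_2$ from that distribution, and put $\gamma=\beta_1\cup\beta_2$. The two parts lie in disjoint sets of blocks, so $\gamma$ is $\Lambda_h\rho^{-2}$-spread. After the insertions, the two branches form the required frame.
\end{proof}

\subsection{Conditioning on compatibility: proof of Lemma \ref{lem:exchange}}
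\label{sec:exchange}
The randomness of $H$ enters only through the next lemma. A \emph{pattern} consists of nodes $a,a'$ with $V(a)\cap V(a')=\emptyset$, a vertex set $R$, index sets $I,J$ with $|R|+|I|+|J|\le\ell$, and a family $\mathcal E$ of $k$-subsets of $R\sqcup I\sqcup J$, each meeting both $I$ and $J$. Let $y\in(V(a)\setminus R)^I$ and $z\in(V(a')\setminus R)^J$ be tuples with distinct entries. Put $X_e(y,z)=1/p$ if substituting $y,z$ into $e$ gives a hyperedge, and $X_e(y,z)=0$ otherwise. A nonnegative measure on such tuples is \emph{flat} if, for every $j\ge0$, prescribing any $j$ coordinates leaves mass at most $n^{-(1-\delta)j}$.

\begin{lemma}[Mixing]\label{lem:mixing}
With high probability, all patterns and all flat measures $\sigma,\nu$ satisfy
\[
\Big|\sum_{y,z}\sigma(y)\nu(z)\Big(\prod_{e\in\mathcal E}X_e(y,z)-1\Big)\Big|\le n^{-\delta}.
\]
\end{lemma}
The proof is in Section \ref{sec:mixing}.

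\begin{proof}[Proof of Lemma \ref{lem:exchange}]
Let $\kappa(\alpha,\beta)$ be the product of $\mathbf 1[e\in H]/p$ over the $k$-subsets $e$ of $R\cup\alpha\cup\beta$ that meet both $\alpha$ and $\beta$. Define the measure $\pi(\alpha,\beta)=\nu(\alpha)\sigma(\beta)\kappa(\alpha,\beta)$, which is supported on compatible pairs. To apply Lemma \ref{lem:mixing} to sets, we list each set in increasing order and group the sets by size. A restriction of a flat measure is flat. Restricting to where a marginal is too large, and then to where it is too small, we find that the marginals of $\pi$ are within $2\ell^2n^{-\delta}\le\eps$ of $\nu$ and $\sigma$ in $\ell_1$.

Put $\zeta=2\Theta_2/\rho$ and $Z_T(\beta)=\sum_{\alpha\supseteq T}\nu(\alpha)\kappa(\alpha,\beta)$. Call $(\alpha,\beta)$ \emph{heavy} if $Z_T(\beta)>\zeta^{-|T|}$ for some nonempty $T\subseteq\alpha$. Then
\[
\pi(\text{heavy})\le\E_\beta\sum_{T\ne\emptyset}\zeta^{|T|}Z_T(\beta)^2\le\sum_{j\ge1}(2\zeta)^jW_j,
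\]
where
\[
W_j=\E_\beta\sum_{|\alpha\cap\alpha'|=j}\nu(\alpha)\nu(\alpha')\kappa(\alpha,\beta)\kappa(\alpha',\beta).
\]

To bound $W_j$, encode $(\alpha,\alpha')$ by the tuple that lists $\alpha\cap\alpha'$, then $\alpha\setminus\alpha'$, then $\alpha'\setminus\alpha$. Prescribe $j_1$ coordinates in the first two parts and $j_2$ in the third. The sets $\alpha$ that fit have mass at most $\Theta_2^{-j_1}$. Each offers at most $\ell^j$ intersections, and for each intersection the sets $\alpha'$ that fit have mass at most $\Theta_2^{-j-j_2}$. So the measure $(\Theta_2/\ell)^j\nu(\alpha)\nu(\alpha')$ on these pairs has total mass at most $1$, and is flat on each size class.

At most $3uj\ell^{k-2}$ factors are common to $\kappa(\alpha,\beta)$ and $\kappa(\alpha',\beta)$. By \eqref{eq:params}, removing the duplicates costs a factor at most $\rho^{j/2}$, and what remains is the product for a pattern. Lemma \ref{lem:mixing}, summed over at most $\ell^3\le n^\delta$ size classes, gives $W_j\le2(\ell\sqrt\rho/\Theta_2)^j$. Hence
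\[
\pi(\text{heavy})\le2\sum_{j\ge1}(4\ell/\sqrt\rho)^j\le\eps .
\]

Delete the heavy pairs, and also those that are heavy with the roles of $\alpha$ and $\beta$ reversed. The remaining measure $\pi'$ has marginals within $3\eps$ of $\nu$ and $\sigma$. For fixed $\beta$ and nonempty $T$, the $\pi'$-mass of $\{\alpha\supseteq T\}$ is at most $\sigma(\beta)\zeta^{-|T|}$. So any restriction of $\pi'(\cdot,\beta)$ with mass at least $\sigma(\beta)/2$ is $\Theta_2/\rho$-spread once normalized.

By hypothesis (2), the sets $\beta$ with $\pi'$-mass at least $\sigma(\beta)/2$ contribute at most $2\eta$ to $\pi'(\cN_2)$. The other sets $\beta$ carry total mass at most $3\eps$. Thus $\pi'(\cN_2)\le5\eta$, and likewise $\pi'(\cN_1)\le5\eta$. After deleting $\cN_1\cup\cN_2$, the marginal on $\beta$ is within $13\eta$ of $\sigma$. With probability at least $1-26\eta$ over $\beta\sim\sigma$, the mass left at $\beta$ is therefore at least $\sigma(\beta)/2$. Normalizing it gives the required distribution.
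\end{proof}

\subsection{Mixing in random hypergraphs: proof of Lemma \ref{lem:mixing}}
\label{sec:mixing}
\begin{proof}
Write $X_e=1+\chi_e$. Then $\chi_e$ has mean zero over $H$, and $|X_e|,|\chi_e|\le1/p$. For $A\subseteq I$ and $B\subseteq J$, say that $(A,B)$ \emph{covers} $e$ if $e\cap I\subseteq A$ or $e\cap J\subseteq B$.

\paragraph{A partial expansion.}
A \emph{sweep} starts with a product and a pair $(A,B)$. While the product has an uncovered factor $X_e$, take the first one in a fixed order and split the product into two terms. In one, the factor is dropped. In the other it becomes $\chi_e$, the set $e$ is \emph{marked}, and $e\cap I$ and $e\cap J$ are added to $A$ and $B$. Continue in each term. A marked set brings a new index to $A$ and a new index to $B$. We fix one of each and call them its \emph{representatives}.

Sweep $\prod_eX_e$ starting from $(\emptyset,\emptyset)$. Each resulting term has a family $M_0$ of marked sets and a final pair $(A_0,B_0)$. Sweep it again starting from $(A_0,\emptyset)$, obtaining newly marked sets $M_1$ and a final pair $(A_1,B_1)$. Both pairs cover every surviving factor, and the term is determined by $(M_0,M_1)$. The term with $M_0=\emptyset$ equals $1$.

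Consider a term $\Psi$ with $|M_0|=h\ge1$. Each $e\in M_1$ has $e\cap I\not\subseteq A_0$, and hence $e\cap J\subseteq B_0$. Therefore $|M_1|\le|B_0|\le(k-1)h$, and there are at most $(\ell^k+1)^{kh}\le n^{\delta kh}$ such terms.

If $|M_1|<h/(2k)$, take $(A,B)=(A_1,B_1)$. Then $|B|<h/2$, so at least $h/2$ sets of $M_0$ have one representative in $A$ and the other outside $B$. Otherwise take $(A,B)=(A_0,B_0)$. Then every set of $M_1$ has one representative in $B$ and the other outside $A$. Exchanging the two sides if necessary, we reach the following situation:
\begin{itemize}
\item $(A,B)$ covers every factor of $\Psi$, and $|A|+|B|\le kh$;
\item there are $g\ge h/(2k)$ marked sets $e_1,\dots,e_g$, with distinct indices $i_f\in e_f\cap A$ and distinct indices $j_f\in(e_f\cap J)\setminus B$, for $f\in[g]$.
\end{itemize}
Write $\Psi=\Psi_1(y,z_B)\Psi_2(y_A,z)$, where $\Psi_2$ collects the factors with $e\cap J\not\subseteq B$. Every factor of $\Psi_1$ meets $B$, and every factor of $\Psi_2$ meets $A$. By \eqref{eq:params}, $|\Psi_1|\le n^{\delta|B|}$ and $|\Psi_2|\le n^{\delta|A|}$.

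\paragraph{A correlation bound.}
Put $C(z,z')=n^{-|A|}\sum_{y_A}\Psi_2(y_A,z)\Psi_2(y_A,z')$. Call $f\in[g]$ \emph{fresh} if $z_{j_f}$ is not an entry of $z'$, and let $g'$ be the number of fresh indices. We claim that with high probability, simultaneously for all terms of all patterns and all $z,z'$,
\begin{equation}\label{eq:corr}
|C(z,z')|\le n^{2\delta|A|}n^{-g'/4}.
\end{equation}
This is trivial for $g'=0$. Otherwise let $t=2\lceil n^{1/5}\rceil$, and expand $\E_H[C^t]$ over $t$ tuples $y_A^1,\dots,y_A^t$.

Suppose that for a fresh $f$, the entry at position $i_f$ of one tuple appears in no other tuple. Substituting that tuple and $z$ into $e_f$ gives a $k$-set that occurs exactly once in the whole product, and it occurs as a factor $\chi$. So the expectation vanishes. In every remaining sequence of tuples, at least $tg'/2$ entries repeat an earlier entry. Such sequences form at most a fraction $(t^2\ell^2/n)^{tg'/2}$ of $[n]^{t|A|}$. Thus
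\[
\E[C^t]\le n^{2\delta|A|t}(t\ell/\sqrt n)^{tg'} .
\]
By Markov's inequality, \eqref{eq:corr} fails with probability at most $(t\ell n^{-1/4})^{tg'}\le2^{-t}$. There are only $\exp(O(\ell^k\log n))$ cases, so a union bound proves the claim.

\paragraph{Bounding the terms.}
Let $\Theta=n^{1-\delta}$, and let $G(y_A,z_B)$ be the sum of $\nu(z)\Psi_2(y_A,z)$ over all $z$ extending $z_B$. For fixed $z'$, the tuples $z$ extending $z_B$ in which $j$ given indices are not fresh have mass at most $\Theta^{-|B|}(\ell/\Theta)^j$. Summing over $z,z'$ extending $z_B$ and using \eqref{eq:corr},
\[
n^{-|A|}\sum_{y_A}G(y_A,z_B)^2=\sum_{z,z'}\nu(z)\nu(z')C(z,z')\le n^{2\delta|A|}\Theta^{-2|B|}\big(n^{-1/4}+\ell/\Theta\big)^g .
\]
The sum of $\sigma(y)|\Psi_1(y,z_B)|$ over all $y$ extending $y_A$ is at most $n^{\delta|B|}\Theta^{-|A|}$. Now sum over $z_B$, and apply Cauchy--Schwarz to the sum over $y_A$. This gives
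\[
\Big|\sum_{y,z}\sigma(y)\nu(z)\Psi\Big|\le n^{2\delta(|A|+|B|)}(2n^{-1/4})^{g/2}\le n^{2\delta kh-h/(18k)} .
\]
Altogether, the terms with $h\ge1$ contribute at most
\[
\sum_{h\ge1}n^{3\delta kh-h/(18k)}\le\sum_{h\ge1}n^{-h/(40k)}\le n^{-\delta}.\qedhere
\]
\end{proof}

\end{document}
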